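# Sobolev Interpolation under Insertions and Deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n<p\le\infty$. We show that an interpolant of $N$ data points, with $L^{m,p}(\mathbb R^n)$ seminorm within a constant factor of the least possible, can be maintained while points are inserted and deleted. Each update, each evaluation of the interpolant, and each evaluation of the trace seminorm up to a constant factor takes $C(\log N)^C$ operations in the worst case, regardless of the geometry of the points. The algorithms known so far redo their one-time work when the set of points changes. We use Israel's keystone construction in a form that can be carried out near a single query point. The local trace norms that it requires are reduced to optimization problems on boundedly many trees.

## 1. Introduction

Whitney [W] asked when a function on a subset of $\mathbb R^n$ extends to a smooth function. For finite subsets this is a problem about fitting functions to data. Fix $m,n\ge1$ and $n<p\le\infty$, and let $L^{m,p}(\mathbb R^n)$ be the space with seminorm $\|F\|=\|\nabla^mF\|_{L^p}$. Its elements are of class $C^{m-1}$, and for $p=\infty$ it is the space $\dot C^{m-1,1}$. For a set $E$ of $N$ points and $f:E\to\mathbb R$, put
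$$\|f\|_E=\inf\{\|F\|:F=f\text{ on }E\}.$$
We write $X\lesssim Y$ if $X\le CY$ with $C=C(m,n,p)$, and $X\approx Y$ if $X\lesssim Y\lesssim X$.

**Question 1.** How quickly can one compute a number $M\approx\|f\|_E$?

**Question 2.** How quickly can one compute an interpolant $F$ of $f$ with $\|F\|\lesssim\|f\|_E$?

**Question 3.** If a point is added to $E$ or removed from it, can $M$ and $F$ be brought up to date without reading the rest of the data?

Questions 1 and 2 have been answered. To our knowledge Question 3 has remained open whenever $m,n\ge2$, even for $L^{2,p}(\mathbb R^2)$ and $C^2(\mathbb R^2)$. We answer it for all $m,n$ and all $n<p\le\infty$.

**Theorem 1.1.** *There is a deterministic data structure that stores a finite set $E\subset[-1,1]^n$ and a function $f:E\to\mathbb R$, starting from $E=\emptyset$. At each moment it determines a function $F\in C^m(\mathbb R^n)$ and a number $M$ such that:*

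1. *$F=f$ on $E$.*
2. *$\|F\|\approx\|f\|_E\approx M$.*
3. *Each of the following takes at most $C(\log(N+2))^C$ operations in the worst case: inserting a pair $(x,f(x))$; deleting one; returning $M$; returning $\partial^\alpha F(z)$ for a given $z\in\mathbb R^n$ and $|\alpha|\le m$.*

*The storage is at most $C(N+1)(\log(N+2))^C$. Queries do not change $F$. All constants depend only on $m,n,p$.*

By scaling, any cube known in advance can replace $[-1,1]^n$. As in [FK], the computer handles exact real numbers. Arithmetic, comparisons, $\exp$, $\log$ and integer parts cost one operation each. So does finding the smallest dyadic cube containing two points, as is usual for compressed quadtrees [HP].

We recall the earlier work. Brudnyi and Shvartsman developed finiteness principles for Whitney's problem and proved them for $C^{1,\omega}$ (see [BS]). Fefferman [F] proved the finiteness principle in all orders, and Fefferman and Klartag [FK] answered Questions 1 and 2 for $C^m$. For finite $p$, Israel [I] constructed bounded linear extension operators for $L^{2,p}(\mathbb R^2)$, $p>2$, and introduced keystone squares. Fefferman, Israel and Luli extended this to all $m,n$ and $p>n$ in [FIL1], and obtained algorithms in [FIL3].

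**Theorem 1.2** ([FK], [FIL3]). *For fixed data in $C^m(\mathbb R^n)$, or in $L^{m,p}(\mathbb R^n)$ with $n<p<\infty$, one can compute the order of magnitude of the trace norm with $CN\log N$ operations. After the same amount of work one can evaluate a nearly optimal interpolant at any point with $C\log N$ operations.*

These algorithms, like those for constrained interpolation in [FP] and [FJL], are built for a fixed set $E$. Question 3 is difficult because interpolation is not local. If $E$ lies on a line in the plane, one new point off the line can dictate the normal derivative at every old point. For finite $p$, linear extension operators cannot in general have bounded depth [FIL2].

A few words on the proof are in order. In [I], one makes a Calderón–Zygmund decomposition and chooses polynomials only on the keystone squares, which are the locally smallest ones. Every other square copies the polynomial of a keystone, to which it is joined by a path of exponentially shrinking squares. Our starting point is that such a path can be abandoned after $O(\log N)$ steps. The decomposition then never has to be stored. The part of it that affects $F(z)$ can be rebuilt from $O(\log^2N)$ evaluations of local trace norms (Sections 5, 6 and 9). We then show that local trace norms are equivalent to the values of convex problems on boundedly many trees (Section 7), and that these values can be maintained (Section 8).

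Labels, monotonic sets and the use of Helly's theorem come from [F] and [FK], and their combination with keystones comes from [FIL1]. Shvartsman [Sh] studied Sobolev jets through $L^p$ majorants. Shifted grids are a standard device (see [Ch]), the polynomial moments in Section 7 are those of Alpert's wavelets [Al], and Section 8 uses the merge-and-reduce technique of [AHV].

Compared with Theorem 1.2, we give up two things.

- The power of $\log N$ is large.
- Our $F$ need not depend linearly on $f$.

**Open Problem.** Does Theorem 1.1 hold with $C\log N$ operations per update and query, and with $F$ linear in $f$?

## 2. Notation and Definitions

We use the norm $|x|=\max_i|x_i|$. A *cube* is a closed ball $B=B(c_B,r_B)$ for this norm, and $aB=B(c_B,ar_B)$. Dyadic cubes $Q$ are half-open and have sidelength $\ell_Q$. Notation for cubes applies to them through their closures. When $p=\infty$, all $\ell^p$ sums are read as maxima.

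Let $\mathcal P$ be the space of polynomials of degree less than $m$, let $d=\dim\mathcal P$, and let $\mathcal I$ be the set of multi-indices of order less than $m$. The Taylor polynomial of $G$ at $y$ is $J_yG\in\mathcal P$. Set
$$s=m-n/p,\qquad \gamma=1-n/p>0,$$
$$P[\alpha]_{y,r}=r^{|\alpha|-s}\partial^\alpha P(y),\qquad |P|_{y,r}=\max_{\alpha\in\mathcal I}|P[\alpha]_{y,r}|.$$
A subscript $B$ stands for $c_B,r_B$. Taylor's formula gives
$$|P|_{z,R}\lesssim (r/R)^\gamma|P|_{y,r}\qquad\text{if } r\le R,\ |y-z|\lesssim R. \tag{2.1}$$
The two norms are equivalent if, in addition, $r\approx R$.

Fix $q\in(n,p)$. For $g\ge0$, extended by zero outside its domain, put
$$g[B]=r_B^{\,n/p-n/q}\|g\|_{L^q(B)},\qquad g^*=(\mathcal M(g^q))^{1/q},$$
where $\mathcal M$ is the uncentered maximal operator over cubes.

A *label* is a set $\mathcal A\subset\mathcal I$ that is monotonic: if $\alpha\in\mathcal A$ and $\alpha+\sigma\in\mathcal I$, then $\alpha+\sigma\in\mathcal A$. The *weight* of any set $\mathcal A\subset\mathcal I$ is
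$$w(\mathcal A)=\sum_{\alpha\in\mathcal A}(s-|\alpha|).$$
Polynomials $(U_\alpha)_{\alpha\in\mathcal A}$ are *dual to $\mathcal A$ at $(y,r)$* if $U_\alpha[\beta]_{y,r}=\mathbf 1_{\alpha=\beta}$ for $\alpha,\beta\in\mathcal A$.

Given polynomials $H_i$, we consider square minors of the matrix $(H_i[\beta]_{y,r})$, counting the empty minor as $1$. We will often use the following fact.

**(2.2)** Replacing $r$ by $\tau r$ multiplies a minor with column set $\mathcal B$ by $\tau^{-w(\mathcal B)}$.

## 3. Background Material

The first lemma collects Hölder's inequality, the maximal theorem and the Sobolev embedding theorem.

**Lemma 3.1.** *Let $B'\subset B$ be cubes and let $g\ge0$.*

*(a) $g[B]\lesssim\|g\|_{L^p(B)}$, $\ g[B]\lesssim r_B^{n/p}\inf_Bg^*$, and $\|g^*\|_{L^p}\lesssim\|g\|_{L^p}$.*

*(b) $(r_{B'}/r_B)^\gamma g[B']\le(r_{B'}/r_B)^{1-n/q}g[B]$.*

*(c) If $|\nabla^mG|\le g$ a.e. on $B$, then $|J_yG-J_zG|_B\lesssim g[B]$ for $y,z\in B$.*

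The next lemma is the basic estimate for Whitney's construction [St, Ch. VI].

**Lemma 3.2.** *Given a finite nonempty $S\subset\mathbb R^n$ and polynomials $(P_x)_{x\in S}$ in $\mathcal P$, there is $G\in C^m(\mathbb R^n)$ with $J_xG=P_x$ on $S$ such that, for $r=\operatorname{dist}(z,S)>0$,*
$$|\nabla^mG(z)|\lesssim r^{-n/p}\max\{|P_x-P_{x'}|_{z,r}:x,x'\in S\cap B(z,Cr)\}.$$

We use three standard data structures. All are deterministic, with worst-case bounds.

**Range trees** [WL]. With $C(\log N)^C$ operations per update or query, one can count the points of $E$ in a box, report two of them, and find their extreme coordinates. We also keep each coordinate in a sorted list with access by rank.

**Compressed quadtrees** [HP, Ch. 2]. Call a dyadic cube *branching* if at least two of its children meet $E$. The branching cubes form a tree under inclusion, and an update changes $O(1)$ of its vertices and edges. These changes can be located with $O(\log N)$ operations. So can the smallest dyadic cube containing $E\cap Q$, for a given dyadic $Q$.

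**Top trees** [AHLT, Theorem 1]. A *cluster* in a forest is a connected set of edges with at most two boundary vertices. A boundary vertex is one that meets an edge outside the cluster or has been declared *exposed*. For each tree of a forest of size $N$, one can maintain a binary hierarchy of clusters of height $O(\log N)$, whose leaves are the edges and whose root is the whole tree. Linking two trees, cutting an edge or exposing a vertex takes $O(\log N)$ operations, including $O(\log N)$ joins and splits of clusters.

## 4. Local Norms and Labels

### 4.1 Local norms

Let $k$ be a positive integer or $\infty$, and let $B$ be a cube, $P\in\mathcal P$ and $t\in\mathbb R$. We consider functions $G\in L^{m,p}(B)$ satisfying
$$|\nabla^mG|\le g\ \text{ a.e. on }B,\qquad G=tf\ \text{ on }S. \tag{4.1}$$

**Definition 4.1.** $\Phi_k(B;P,t)$ is the infimum of the $\lambda>0$ for which there is a $g\ge0$ with $\|g\|_{L^p(B)}\le\lambda$ and the following property. For each $S\subset E\cap B$ with $\#S\le k$, some $G$ satisfies (4.1) and $|J_{c_B}G-P|_B\le\lambda$.

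This is a seminorm in $(P,t)$. It increases with $k$, and $\Phi_k(B;P,0)\le|P|_B$. For $k=\infty$ it is the local trace norm:
$$\Phi_\infty(B;P,t)=\inf_{G=tf\text{ on }E\cap B}\max\{\|\nabla^mG\|_{L^p(B)},\,|J_{c_B}G-P|_B\}.$$

We say that $P$ is *$(k,g,t)$-attained at $y$ in $B$* if, for each $S\subset E\cap B$ with $\#S\le k$, some $G$ satisfies (4.1) and $J_yG=P$. In that case
$$\Phi_k(B';P,t)\le\|g\|_{L^p(B')}\quad\text{for every cube }B'\subset B\text{ centered at }y. \tag{4.2}$$
If each $P_i$ is $(k,g_i,t_i)$-attained at $y$, then $\sum a_iP_i$ is $(k,\sum|a_i|g_i,\sum a_it_i)$-attained there.

**Lemma 4.1.** *(a) If $\Phi_{(d+1)k}(B;P,t)<\lambda$, there is a $g$ with $\|g\|_{L^p(B)}\le\lambda$ such that at each $y\in B$ some $P'$ is $(k,g,t)$-attained, with $|P'-P|_B\lesssim\lambda$.*

*(b) If $P$ is $((d+1)k,g,t)$-attained at $y$ in $B$, and $y,z\in B'\subset B$, then some $P'$ is $(k,g,t)$-attained at $z$, with $|P'-P|_{B'}\lesssim g[B']$.*

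*Proof.* For (a), take $g$ from Definition 4.1. For each $S$ with $\#S\le k$, consider the convex set of jets $J_yG$, where $G$ is as in that definition. Any $d+1$ of these sets have a common point, as one sees by taking the union of the sets $S$. By Helly's theorem they all contain some $P'$. The estimate follows from Lemma 3.1(c). For (b), argue in the same way with the jets $J_zG$ of the functions satisfying (4.1) and $J_yG=P$. ∎

### 4.2 Producing labels

**Lemma 4.2.** *Let $B$ be a cube, let $0<\theta\le1$, and put $\phi=\Phi_k(\theta B;\cdot,0)$. Let $H_1,\dots,H_l$ satisfy $\phi(H_i)\le1$, and let $\mathcal B_0$ be the column set of a minor of $(H_i[\beta]_B)$ of largest absolute value. Then there are a label $\mathcal B$ with $w(\mathcal B)\ge w(\mathcal B_0)$ and polynomials $(U_\beta)$, dual to $\mathcal B$ at $B$, such that*
$$|U_\beta|_B\le C,\qquad\phi(U_\beta)\le C.$$
*The constant does not depend on $\theta$ or $k$.*

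*Proof.* By rescaling, assume $B=B(0,1)$. Combine the rows of the largest minor to obtain polynomials $(Y_\beta)$ dual to $\mathcal B_0$. By Cramer's rule, the coefficients of these combinations and all coordinates of the $Y_\beta$ are ratios of minors to the largest one. Hence $|Y_\beta|_B\le1$ and $\phi(Y_\beta)\le d$.

We claim that $\phi(J_0(z^\sigma Y_\beta))\lesssim1$ for $\sigma\in\mathcal I$. Let $g$ and $G$ be as in the definition of $\phi(Y_\beta)$, with $\lambda=2d$. By (2.1) and Lemma 3.1(c), the derivatives of $G$ of order less than $m$ are bounded on $\theta B$. So $z^\sigma G$ vanishes on $S$ and satisfies $|\nabla^m(z^\sigma G)|\lesssim g+1$. Also
$$|J_0(z^\sigma G)-J_0(z^\sigma Y_\beta)|_{\theta B}\lesssim|J_0G-Y_\beta|_{\theta B}\lesssim 1.$$
This proves the claim.

Let $I$ be the span of the polynomials $J_0(z^\sigma Y_\beta)$. Order $\mathcal I$ by degree and then lexicographically. Let $\mathcal B$ be the set of least indices of the nonzero elements of $I$. Multiplication by $z^\sigma$ shifts the least index by $\sigma$, so $\mathcal B$ is a label. By elimination, $I$ has a basis dual to $\mathcal B$.

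The number of $\beta\in\mathcal B$ with $|\beta|\le j$ is the dimension of the truncation of $I$ to degree $j$. It is therefore at least the corresponding number for $\mathcal B_0$. Since
$$w(\mathcal B)=\gamma\,\#\mathcal B+\sum_{j=0}^{m-2}\#\{\beta\in\mathcal B:|\beta|\le j\},$$
we get $w(\mathcal B)\ge w(\mathcal B_0)$.

It remains to bound the coefficients that express the dual basis in terms of the $J_0(z^\sigma Y_\beta)$. If $(Y_\beta)$ is perturbed slightly, the same coefficients give a family whose $\mathcal B$-minor is a matrix near the identity. This family can be made dual to $\mathcal B$ by a bounded correction. The families $(Y_\beta)$ dual to $\mathcal B_0$ with $|Y_\beta|_B\le1$ form a compact set. A finite cover of it yields a choice of $\mathcal B$, and of coefficients, with a uniform bound. ∎

### 4.3 Test norms and the main proposition

The construction will see the data through *test norms*. These are seminorms $\Psi_k(B;P,t)$ such that, for a fixed $A\ge1$,
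$$\Phi_k(A^{-1}B;P,t)\lesssim\Psi_k(B;P,t)\lesssim\Phi_k(B;P,t). \tag{4.3}$$
We will use the construction twice. First we take $k$ finite and $\Psi_k=\Phi_k$. Then we take $k=\infty$ and a computable $\Psi_\infty$.

Let $\Lambda$ be a constant large enough that the polynomials in Lemma 4.2 satisfy $|U_\beta|_B\le\Lambda$ and $\Psi_k(\theta B;U_\beta,0)\le\Lambda$. It does not depend on $\theta$. We fix $\theta\le1/A$ in the next lemma, and write $B^\flat=A^{-1}\theta B$.

**Definition 4.2.** A cube $B$ *carries the label $\mathcal A$ at order $k$* if there are polynomials $(U_\alpha)$, dual to $\mathcal A$ at $B$, with $|U_\alpha|_B\le\Lambda$ and $\Psi_k(\theta B;U_\alpha,0)\le\Lambda$.

Every cube carries the empty label.

**Lemma 4.3.** *The following holds if $\theta$ is a small enough constant. Let $B_0=B(x_0,R_0)$ carry $\mathcal A$ at order $(d+1)k$. Then there is a $g_0$ with $\|g_0\|_{L^p(B_0^\flat)}\lesssim1$ such that, for each $y\in B_0^\flat$, there are polynomials $(U^y_\alpha)$ with these properties:*

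- *they are dual to $\mathcal A$ at $(y,R_0)$;*
- *$|U_\alpha^y|_{y,R_0}\lesssim1$;*
- *they are $(k,g_0,0)$-attained at $y$ in $B_0^\flat$.*

*Proof.* By (4.3) and Lemma 4.1(a), there are majorants $g_\alpha$, independent of $y$, and polynomials $U'_\alpha$ attained at $y$, with $\|g_\alpha\|_{L^p}\le C$ and $|U'_\alpha-U_\alpha|_{B_0^\flat}\le C$. Here $C$ does not depend on $\theta$. By (2.1) and Taylor's formula,
$$|U_\alpha'[\beta]_{y,R_0}-U_\alpha[\beta]_{B_0}|\le C\theta^\gamma.$$
For small $\theta$, the inverse of the matrix $(U'_\alpha[\beta]_{y,R_0})_{\alpha,\beta\in\mathcal A}$ has entries of size at most $2$. Use it to recombine the $U'_\alpha$, and take $g_0=2\sum g_\alpha$. ∎

Let $\operatorname{ht}(\mathcal A)$ be the number of distinct weights of labels that exceed $w(\mathcal A)$.

**Proposition 4.1.** *There is a constant $\epsilon>0$ with the following property. Let $k=\infty$, or let $k=(d+1)^{2j}$ with $j>\operatorname{ht}(\mathcal A)$. Suppose $B_0=B(x_0,R_0)$ carries $\mathcal A$ at order $k$, and let $P_0\in\mathcal P$ and $t\in\mathbb R$. Then the construction in Sections 5 and 6 produces $F\in C^m(\epsilon B_0)$ with $F=tf$ on $E\cap\epsilon B_0$ and*
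$$\|\nabla^mF\|_{L^p(\epsilon B_0)}+|J_{x_0}F-P_0|_{\epsilon B_0}\lesssim\Phi_k(B_0^\flat;P_0,t).$$

The proof is by induction on $\operatorname{ht}(\mathcal A)$. The argument below also covers $\operatorname{ht}(\mathcal A)=0$, where no recursive call occurs.

## 5. A Calderón–Zygmund Decomposition

Fix the data of Proposition 4.1. Put $k'=k/(d+1)^2$ and $\rho=\epsilon R_0$. We require $5\epsilon\le\theta/A$, so that $B(x_0,5\rho)\subset B_0^\flat$. One more condition on $\epsilon$ appears in Lemma 6.1.

### 5.1 OK cubes and CZ cubes

**Definition 5.1.** A cube $B$ is *OK* if $B^\flat$ contains at most one point of $E$, or if $B$ carries at order $k'$ a label of weight greater than $w(\mathcal A)$. Otherwise $B$ is *rigid*.

For $y\in B(x_0,4\rho)$, put
$$\delta^*(y)=\min\bigl(\rho,\ \inf\{R:B(y,R)\text{ contains a rigid cube}\}\bigr).$$
This function is $1$-Lipschitz. It has a positive lower bound, since every rigid cube contains two points of $E$.

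The construction needs only an approximation to $\delta^*$. Fix a constant $K\ge2$. A *witness rule* assigns to each $y$ a number $\delta(y)\le\rho$ with
$$\delta^*(y)\le\delta(y)\le K\delta^*(y),$$
and, when $\delta(y)<\rho$, a rigid cube $W(y)\subset B(y,\delta(y))$. Such a rule exists with $K=2$: take $\delta=\min(\rho,2\delta^*)$. We fix any witness rule. Constants may depend on $K$.

Let $\epsilon'=\epsilon/(2K)$. The *CZ cubes* are the dyadic cubes $Q$, with center $y_Q\in B(x_0,2\rho)$, such that
$$\epsilon'\delta(y_Q)/(8K)\le\ell_Q\le\epsilon'\delta(y_Q).$$
They may overlap. To each we attach the cube $B_Q=B(y_Q,\delta(y_Q)/(2K))$.

**Lemma 5.1.** *There are finitely many CZ cubes, and they cover $\epsilon B_0$. Each $B_Q$ is OK, $2Q\subset\epsilon B_Q$, and $\delta^*\approx\ell_Q$ on $B_Q$. Each $B_Q$ meets boundedly many others.*

*Proof.* Let $z\in\epsilon B_0$. Take the dyadic cube $Q\ni z$ whose sidelength lies in $(\epsilon'\delta^*(z)/4,\epsilon'\delta^*(z)/2]$. Then $\frac12\delta^*(z)\le\delta(y_Q)\le2K\delta^*(z)$, so $Q$ is a CZ cube.

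The radius of $B_Q$ is at most $\delta^*(y_Q)/2$. Hence $B_Q$ is OK, and $\delta^*\approx\delta^*(y_Q)\approx\ell_Q$ on $B_Q$. The radius of $\epsilon B_Q$ is $\epsilon'\delta(y_Q)\ge\ell_Q$, which gives $2Q\subset\epsilon B_Q$. If $B_Q$ meets $B_{Q'}$, then $\ell_{Q'}\approx\ell_Q$ and $|y_Q-y_{Q'}|\lesssim\ell_Q$. Only boundedly many dyadic cubes $Q'$ satisfy this. Finiteness follows from the lower bound on $\delta^*$. ∎

### 5.2 Keystone cubes

Call a CZ cube $Q$ *large* if $\delta(y_Q)\ge\rho/(4K)$, and *small* otherwise. There are boundedly many large cubes. Set
$$L=\lceil(p-n)^{-1}\log_2(N+2)\rceil,$$
with $L=0$ if $p=\infty$.

Let $Q$ be small. Choose a point $x_Q\in E\cap W(y_Q)$. Then $\delta^*(x_Q)\le2\delta(y_Q)$, so
$$\delta(x_Q)\le2K\delta(y_Q)<\rho.$$
We follow a path that starts at $y_0=x_Q$.

**Path procedure.** If $i=L$, stop. Otherwise take a grid of boundedly many points in $B(y_i,\delta(y_i))$ that comes within $\delta(y_i)/(4K)$ of every point of that cube. If some grid point $z$ has $\delta(z)\le\delta(y_i)/2$, put $y_{i+1}=z$ and continue. If not, stop.

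When the procedure stops at $y_i$, we set $Q^\#=W(y_i)$ and call it the *keystone* of $Q$. The steps shrink geometrically, so
$$Q^\#\subset B(y_Q,5K\delta(y_Q)).$$
If the procedure stops before step $L$, every grid point has $\delta^*>\delta(y_i)/(2K)$. Hence
$$r_{Q^\#}\le\delta(y_i)\le4K\delta^*(z)\qquad\text{for all }z\in Q^\#. \tag{5.1}$$
If it stops at step $L$, then instead
$$r_{Q^\#}\le2^{-L}\delta(x_Q). \tag{5.2}$$

For $g\ge0$ and small $Q$, put
$$e_Q=g[B(y_Q,7K\delta(y_Q))]+(r_{Q^\#}/\ell_Q)^\gamma\|g\|_{L^p(Q^\#)}.$$
The following lemma shows that stopping after $L$ steps does no harm.

**Lemma 5.2.** $\bigl(\sum_{Q\text{ small}}e_Q^p\bigr)^{1/p}\lesssim\|g\|_{L^p}$.

*Proof.* For $p=\infty$ this is immediate, so let $p<\infty$. The first term of $e_Q$ is at most $C\|g^*\|_{L^p(Q)}$. These terms sum correctly by Lemmas 3.1(a) and 5.1.

For the second term, note that $\gamma p=p-n$. Consider first the cubes satisfying (5.1), and fix a point $z$. If $z\in Q^\#$, then $|z-y_Q|\lesssim\ell_Q$, and so $\delta^*(z)\lesssim\ell_Q$. There are boundedly many such $Q$ of each sidelength. Therefore
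$$\sum_{Q:\,z\in Q^\#}(r_{Q^\#}/\ell_Q)^{p-n}\lesssim\sum_{2^i\gtrsim\delta^*(z)}(\delta^*(z)/2^i)^{p-n}\lesssim1.$$
Integrating against $g^p$ bounds their contribution by $C\|g\|_{L^p}^p$.

For the cubes satisfying (5.2), fix $x\in E$. If $x_Q=x$, then $|x-y_Q|\lesssim\ell_Q$ and $\delta(x)\lesssim\ell_Q$. The same geometric series gives
$$\sum_{Q:\,x_Q=x}(r_{Q^\#}/\ell_Q)^{p-n}\lesssim2^{-L(p-n)}\le\frac1{N+2}.$$
Summing over the $N$ points of $E$, and using $\|g\|_{L^p(Q^\#)}\le\|g\|_{L^p}$, finishes the proof. ∎

## 6. Choosing the Polynomials and Patching

### 6.1 Comparison polynomials

Let $V$ be the space of $H\in\mathcal P$ with $\partial^\alpha H\equiv0$ for all $\alpha\in\mathcal A$. Since $\mathcal A$ is monotonic, $H\in V$ as soon as these derivatives vanish at one point.

The objects introduced in this subsection are used only in the estimates. Fix $\lambda>\Phi_k(B_0^\flat;P_0,t)$. Take $g_0$ and $U_\alpha^y$ from Lemma 4.3. By Lemma 4.1(a), there is a $g_1$ with $\|g_1\|_{L^p}\le\lambda$ such that at each $y\in B_0^\flat$ some $\tilde P^y$ is $((d+1)k',g_1,t)$-attained, with $|\tilde P^y-P_0|_{y,R_0}\lesssim\lambda$. Put
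$$P^y=\tilde P^y-\sum_{\alpha\in\mathcal A}(\tilde P^y-P_0)[\alpha]_{y,R_0}\,U_\alpha^y,\qquad g=g_1+C\lambda g_0,$$
with $C\ge1$ large. Then $\|g\|_{L^p}\lesssim\lambda$, and
$$P^y\in P_0+V,\qquad|P^y-P_0|_{y,R_0}\lesssim\lambda,\qquad P^y\text{ is }((d+1)k',g,t)\text{-attained at }y. \tag{6.1}$$

**Lemma 6.1.** *Let $\epsilon$ be small enough, and let $B=B(c,r)\subset B_0^\flat$ be rigid, with $r\le\rho$. Then*

*(a) $|U^c_\alpha|_{c,R}\lesssim(R/R_0)^{|\alpha|-s}$ for $\alpha\in\mathcal A$ and $r\le R\le R_0$;*

*(b) $|H|_B\lesssim\Phi_{k'}(\theta B;H,0)$ for $H\in V$.*

*Proof.* Put $\tau=r/R_0$ and $\phi=\Phi_{k'}(\theta B;\cdot,0)$. By (4.2), $\phi(U_\alpha^c)\le C_1$ for a constant $C_1\ge1$.

Consider the polynomials $U_\alpha^c/C_1$, possibly together with one more polynomial $H$ satisfying $\phi(H)\le1$ and $|H|_{c,R_0}\le1$. Since $B$ is rigid, Lemma 4.2 shows that the largest minor of this family at $B$ has a column set of weight at most $w(\mathcal A)$. The minors at $(c,R_0)$ are bounded. So by (2.2),
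$$\text{every minor at }B\text{ is at most }C_2\tau^{-w(\mathcal A)}\text{ in absolute value}. \tag{6.2}$$

For $\beta\notin\mathcal A$, take the rows $U^c_{\alpha'}/C_1$, $\alpha'\in\mathcal A$, and the columns $(\mathcal A\setminus\{\alpha\})\cup\{\beta\}$. This minor is
$$\pm C_1^{-\#\mathcal A}\,\tau^{-w(\mathcal A)}\,\tau^{s-|\alpha|}\,U^c_\alpha[\beta]_B.$$
Thus (6.2) gives (a) for $R=r$, the coordinates in $\mathcal A$ being known explicitly. For $R=R_0$, (a) is part of Lemma 4.3. Each quantity $(R/R_0)^{s-|\alpha|}|U^c_\alpha[\beta]_{c,R}|$ is monotone in $R$, so (a) holds in between.

Let $C_3=2C_2C_1^d$, and require $C_3\epsilon^\gamma\le1$. If (b) fails with the constant $C_3$, there is $H\in V$ with $\phi(H)\le1$ and $|H|_B=C_3$. Then $|H|_{c,R_0}\le C_3\tau^\gamma\le1$. Choose $\beta\notin\mathcal A$ with $|H[\beta]_B|=C_3$. The minor with columns $\mathcal A\cup\{\beta\}$ has absolute value $C_1^{-\#\mathcal A}C_3\tau^{-w(\mathcal A)}$, contradicting (6.2). ∎

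### 6.2 The keystone polynomials

For a rigid cube $B$, choose $P_B\in P_0+V$ minimizing $\Psi_{k'}(A\theta B;P,t)$. For a CZ cube $Q$, define
$$P_Q=P_{Q^\#}\ \text{ if }Q\text{ is small},\qquad P_Q=P_0\ \text{ if }Q\text{ is large}.$$

**Lemma 6.2.** *Let $B=B(c,r)$ be rigid, with $r\le\rho$ and $B\subset B'=B(y,R)\subset B_0^\flat$. Then*
$$|P^y-P_B|_{B'}\lesssim g[B']+(r/R)^\gamma\|g\|_{L^p(B)}.$$

*Proof.* By Lemma 4.1(b), some $\tilde P$ is $(k',g,t)$-attained at $c$, with $|\tilde P-P^y|_{B'}\lesssim g[B']$. For $\alpha\in\mathcal A$ put $a_\alpha=(\tilde P-P_0)[\alpha]_{c,R_0}$. Since $P^y-P_0\in V$, we may replace $P_0$ by $P^y$ here. Therefore
$$|a_\alpha|\lesssim(R/R_0)^{s-|\alpha|}g[B']\lesssim\lambda.$$
The polynomial $P'=\tilde P-\sum a_\alpha U_\alpha^c$ lies in $P_0+V$ and is $(k',Cg,t)$-attained at $c$. By Lemma 6.1(a),
$$|P'-P^y|_{B'}\lesssim g[B'].$$

By (4.3), the choice of $P_B$, and (4.2),
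$$\Phi_{k'}(\theta B;P_B,t)\lesssim\Psi_{k'}(A\theta B;P_B,t)\le\Psi_{k'}(A\theta B;P',t)\lesssim\|g\|_{L^p(B)}.$$
The same bound holds for $\Phi_{k'}(\theta B;P',t)$. Subtracting and applying Lemma 6.1(b) to $P_B-P'\in V$, we get
$$|P_B-P'|_B\lesssim\|g\|_{L^p(B)}.$$
Now apply (2.1). ∎

Put $e_Q=\lambda$ for large $Q$. For small $Q$ and $y\in B_Q$, apply Lemma 6.2 with $B=Q^\#$ and $R=6K\delta(y_Q)$. For large $Q$, use (6.1). Together with Lemma 5.2 this gives
$$|P^y-P_Q|_{y,\ell_Q}\lesssim e_Q\quad(y\in B_Q),\qquad\Bigl(\sum_Qe_Q^p\Bigr)^{1/p}\lesssim\lambda. \tag{6.3}$$

### 6.3 Proof of Proposition 4.1

Put $\lambda_Q=\|g\|_{L^p(B_Q)}+e_Q$. By (4.2), (6.3) and Lemma 5.1,
$$\Phi_{k'}(B_Q^\flat;P_Q,t)\lesssim\lambda_Q,\qquad\Bigl(\sum_Q\lambda_Q^p\Bigr)^{1/p}\lesssim\lambda.$$
Since $B_Q$ is OK, we can define $F_Q$ on $\epsilon B_Q$ as follows.

- If $E\cap B_Q^\flat=\emptyset$, let $F_Q=P_Q$.
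- If $E\cap B_Q^\flat=\{x\}$, let $F_Q=P_Q+tf(x)-P_Q(x)$.
- Otherwise $B_Q$ carries a label of greater weight. Let $F_Q$ be given by the induction hypothesis for $B_Q$, that label, $k'$ and $P_Q$.

In each case $F_Q=tf$ on $E\cap2Q$. By Lemma 3.1(c),
$$\|\nabla^mF_Q\|_{L^p(2Q)}+\sup_{z\in2Q}|J_zF_Q-P_Q|_{z,\ell_Q}\lesssim\lambda_Q. \tag{6.4}$$

Let $\psi_Q\ge0$ be a rescaled copy of a fixed piecewise polynomial $C^m$ bump, equal to $1$ on $Q$ and supported in the interior of $2Q$. On $\epsilon B_0$ define
$$\varphi_Q=\frac{\psi_Q}{\sum_{Q'}\psi_{Q'}},\qquad F=\sum_Q\varphi_QF_Q.$$
By Lemma 5.1, $|\partial^\alpha\varphi_Q|\lesssim\ell_Q^{-|\alpha|}$ for $|\alpha|\le m$. Clearly $F=tf$ on $E\cap\epsilon B_0$.

Let $z\in Q\cap2Q'$. Comparing both $P_Q$ and $P_{Q'}$ with $P^z$, we obtain from (6.3) and (6.4)
$$|J_zF_{Q'}-P_Q|_{z,\ell_Q}\lesssim\lambda_Q+\lambda_{Q'}.$$
Differentiating $F-P_Q=\sum_{Q'}\varphi_{Q'}(F_{Q'}-P_Q)$ gives
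$$\|\nabla^mF\|_{L^p(Q\cap\epsilon B_0)}\lesssim\sum_{Q':\,2Q'\cap Q\ne\emptyset}\lambda_{Q'}.$$
Each such sum has boundedly many terms, and each $Q'$ occurs in boundedly many of them. Hence $\|\nabla^mF\|_{L^p(\epsilon B_0)}\lesssim\lambda$.

The same identity at $x_0$, with (6.3), (6.1) and (2.1), gives $|J_{x_0}F-P_0|_{\epsilon B_0}\lesssim\lambda$. The function $F$ does not depend on $\lambda$, so the proposition follows. ∎

Take $\Psi_k=\Phi_k$, $A=1$, $K=2$ and $\mathcal A=\emptyset$. We obtain the following.

**Corollary 6.1.** *There are constants $k_*<\infty$ and $0<\epsilon_*<1$ such that, for every cube $B$,*
$$\Phi_\infty(\epsilon_*B;P,t)\lesssim\Phi_{k_*}(B;P,t).$$

From now on $k_*$ and $\epsilon_*$ are fixed. The constants $A,\Lambda,\theta,\epsilon,K$ will be chosen afresh for the second use of the construction.

## 7. A Tree Model for the Local Norms

### 7.1 One dyadic grid

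Let $\mathcal D$ be a dyadic grid, and let $\pi_Q$ be the $L^2(Q)$ projection onto $\mathcal P$. We first express the change in $\pi_QG$ from a cube to its children through finitely many moments of $\nabla^mG$.

**Lemma 7.1.** *For each child $Q'$ of $Q\in\mathcal D$ there is a linear map $\mathcal L_{Q'}$, from integrable arrays $Z=(Z_\alpha)_{|\alpha|=m}$ on $Q$ to $\mathcal P$, such that*
$$\pi_{Q'}G-\pi_QG=\mathcal L_{Q'}(\nabla^mG),\qquad|\mathcal L_{Q'}Z|_Q\lesssim\ell_Q^{\,n/p-n}\int_Q|Z|.$$
*The map $\mathcal L_{Q'}$ depends only on the moments of $Z$ of degree at most $D=D(m,n)$ over the children of $Q$.*

*Proof.* Assume $Q=[0,1)^n$. Call a function *piecewise polynomial* if it is a polynomial on each child of $Q$ and vanishes outside $Q$. Each coefficient of $\pi_{Q'}G-\pi_QG$ equals $\int G\psi$ for a piecewise polynomial $\psi$ orthogonal to $\mathcal P$. It suffices to write
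$$\psi=\sum_{|\alpha|=m}\partial^\alpha\kappa_\alpha$$
in the sense of distributions on $\mathbb R^n$, with each $\kappa_\alpha$ piecewise polynomial.

Let $b(u)=u^m(1-u)^m\mathbf 1_{[0,1]}(u)$. In one variable, every piecewise polynomial has the form $\sum_{i<m}c_ib^{(i)}+\kappa^{(m)}$ with $\kappa$ piecewise polynomial. To see this, choose the $c_i$ to remove the moments of order less than $m$, and integrate $m$ times. Taking tensor products, we obtain
$$\psi=\sum_{|\alpha|<m}c_\alpha\partial^\alpha(b^{\otimes n})+\sum_{|\alpha|=m}\partial^\alpha\kappa_\alpha.$$
Testing against monomials of increasing degree shows that every $c_\alpha$ vanishes. ∎

Let $\Pi_Q$ be the $L^2(Q)$ projection onto arrays of polynomials of degree at most $D$.

A child $Q$ of a branching cube is *terminal* if it is not itself branching. There are two kinds of terminal cube.

- $Q$ contains at most one point of $E$. We put $O_Q=Q$.
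- The smallest cube $\hat Q\in\mathcal D$ containing $E\cap Q$ is branching and is a proper subcube of $Q$. We put $O_Q=Q\setminus\hat Q$.

The sets $O_Q$ are disjoint, and $|O_Q|\ge|Q|/2$.

To each branching or terminal cube $Q$ attach unknowns $P_Q\in\mathcal P$ and $\mu_Q\in\operatorname{range}\Pi_Q$. For branching $Q$, let $\mu$ be the function equal to $\mu_{Q'}$ on each child $Q'$, and impose the linear equations
$$\mu_Q=\Pi_Q\mu,\qquad P_{Q'}-P_Q=\mathcal L_{Q'}\mu\quad\text{for each child }Q'. \tag{7.1}$$
The *cost* $\omega_Q$ of a terminal cube is the maximum of those of the following quantities that apply:

- $\ell_Q^{n/p}$ times the largest coefficient of $\mu_Q$, in absolute value, after rescaling $Q$ to the unit cube;
- $\ell_Q^{-s}|P_Q(x)-tf(x)|$, if $E\cap Q=\{x\}$;
- $|P_Q-P_{\hat Q}|_Q$, if $Q$ is of the second kind.

For a branching cube $v$, let $T_v(P,t)$ be the minimum of $(\sum_{Q\subset v}\omega_Q^p)^{1/p}$, subject to $P_v=P$ and to (7.1) for all branching $Q\subset v$. This is a finite seminorm, since $\mu_Q=0$, $P_Q=P$ is admissible.

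**Lemma 7.2.** *(a) If $G=tf$ on $E\cap v$, then $T_v(\pi_vG,t)\lesssim\|\nabla^mG\|_{L^p(v)}$.*

*(b) Given $P$ and $t$, there are a function $g$ with $\|g\|_{L^p}=T_v(P,t)$ and polynomials $(P_x)_{x\in E\cap v}$ such that $P_x(x)=tf(x)$,*
$$|P_x-P|_v\lesssim T_v(P,t),\qquad|P_x-P_{x'}|_Q\lesssim g[Q]\quad\text{whenever }x,x'\in Q\in\mathcal D.$$

*Proof.* (a) Take $P_Q=\pi_QG$ and $\mu_Q=\Pi_Q\nabla^mG$. Then (7.1) holds by Lemma 7.1. Let $g=|\nabla^mG|\mathbf 1_v$. Since $\pi_Q$ fixes $\mathcal P$, Lemma 3.1(c) gives $|\pi_QG-J_xG|_Q\lesssim g[Q]$ for $x\in Q$. With (2.1) and Lemma 3.1(a,b), this yields
$$\omega_Q\lesssim g[Q]\lesssim\|g^*\|_{L^p(O_Q)}.$$
Now sum over the disjoint sets $O_Q$.

(b) Take a minimizing assignment and put
$$g=\sum_{Q\subset v\text{ terminal}}\omega_Q|O_Q|^{-1/p}\mathbf 1_{O_Q}.$$
For terminal $Q$ we have $\omega_Q\lesssim g[Q]$ and $\int_Q|\mu_Q|\lesssim\int_{O_Q}g$.

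Let $Q\subset v$ be branching. The maximal terminal cubes strictly inside $Q$ partition it. Let $Z$ be the function equal to $\mu_{Q''}$ on each such cube $Q''$. Iterating the first equation in (7.1) gives $\mu_{Q'}=\Pi_{Q'}Z$ for each child $Q'$ of $Q$. Hence
$$|P_{Q'}-P_Q|_Q=|\mathcal L_{Q'}Z|_Q\lesssim\ell_Q^{\,n/p-n}\int_Qg\lesssim g[Q].$$

For $x\in E\cap v$, let $Q$ be the terminal cube with $E\cap Q=\{x\}$, and put $P_x=P_Q+tf(x)-P_Q(x)$. Descend to $x$ from any branching cube $Q_0\subset v$ that contains it. The step taken from a cube $Q$ changes the polynomial by at most $Cg[Q]$ in the norm $|\cdot|_Q$, and the sidelengths strictly decrease. By (2.1) and Lemma 3.1(b), the changes form a geometric series, so
$$|P_x-P_{Q_0}|_{Q_0}\lesssim g[Q_0].$$
Apply this with $Q_0=v$, and with $Q_0$ the smallest cube containing $x$ and $x'$. ∎

### 7.2 Several grids

Fix an odd integer $h>n(k_*^2+1)$ and a large power of two $\bar R$. For $0\le j<h$, let $\mathcal D_j$ consist of the dyadic cubes of sidelength at most $\bar R$, translated by $(j\bar R/h)(1,\dots,1)$. We take $\bar R$ larger than every sidelength that occurs below. None of the estimates depends on it.

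Given a cube $B$, let $\ell$ be the power of two in $(2hr_B,4hr_B]$. Say that $j$ *suits* $B$ if $B$ lies in a cube of $\mathcal D_j$ of sidelength $\ell$. Since $h$ is odd, the shifts are distinct multiples of $\ell/h$ modulo $\ell$, and $\ell/h>2r_B$. In each coordinate, therefore, at most one grid has a wall of that level meeting $B$. So all but at most $n$ values of $j$ suit $B$.

Suppose $B$ contains at least two points of $E$. For $j$ that suits $B$, let $Q^j\in\mathcal D_j$ be the cube just described. Let $v_j$ be the smallest cube of $\mathcal D_j$ containing $E\cap Q^j$. It is branching. Put
$$T(B;P,t)=\max_{j\text{ suits }B}\ \min_{P'}\bigl(T_{v_j}(P',t)+|P-P'|_B\bigr).$$

**Proposition 7.1.** $\ \Phi_\infty(\epsilon_*B;P,t)\lesssim T(B;P,t)\lesssim\Phi_\infty(4hB;P,t)$.

*Proof.* Each $Q^j$ lies in $4hB$. The second inequality thus follows from Lemma 7.2(a) and Lemma 3.1(c).

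For the first, Corollary 6.1 reduces us to showing that $\Phi_{k_*}(B;P,t)\lesssim T(B;P,t)$. For each $j$ that suits $B$, apply Lemma 7.2(b) to the minimizing $P'$, and call the resulting function $g_j$. Put $g=C\sum_jg_j^*$. Then $\|g\|_{L^p}\lesssim T(B;P,t)$.

Let $S\subset E\cap B$ with $1\le\#S\le k_*$. For each pair of distinct $x,x'\in S$, take a cube of sidelength $|x-x'|$ containing both. By the choice of $h$, some $j$ suits $B$ and all of these cubes. Use the polynomials $P_x$ of that grid, and let $G$ be their extension from $S$ given by Lemma 3.2. Then $G=tf$ on $S$.

Let $r=\operatorname{dist}(z,S)>0$ and $x,x'\in S\cap B(z,Cr)$. These two points lie in a cube of $\mathcal D_j$ of sidelength at most $C'r$. By Lemma 7.2(b), (2.1) and Lemma 3.1,
$$|P_x-P_{x'}|_{z,r}\lesssim g_j[B(z,C''r)]\lesssim r^{n/p}g_j^*(z).$$
Hence $|\nabla^mG|\le g$ a.e. Finally, for $x\in S$,
$$|J_{c_B}G-P|_B\le|J_{c_B}G-J_xG|_B+|P_x-P|_B\lesssim T(B;P,t).\qquad∎$$

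## 8. Maintaining the Tree Model

An *extended polyhedral seminorm* on a space of bounded dimension is given by a subspace $Y$ and a list of linear functionals $\xi_i$. It equals $\max_i|\xi_i(u)|$ on $Y$ and $+\infty$ off $Y$.

**Lemma 8.1.** *Let $\phi_1,\phi_2$ be extended polyhedral seminorms in the variables $(u,u')$, and let $0<\eta\le1$. Then*
$$\phi(u)=\min_{u'}\bigl(\phi_1(u,u')^p+\phi_2(u,u')^p\bigr)^{1/p}$$
*can be approximated within a factor $1+\eta$ by an extended polyhedral seminorm with at most $C\eta^{-C}$ functionals. The work is polynomial in $1/\eta$ and the lengths of the given lists.*

*Proof.* Approximate the $\ell^p$ norm on $\mathbb R^2$ by a maximum of $O(1/\eta)$ linear forms. Eliminate the coordinates of $u'$ one at a time, using a linear equation when one involves that coordinate and Fourier–Motzkin elimination otherwise. Since the dimension is bounded, the resulting list has polynomial length.

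Restrict these functionals to the resulting subspace. Among them choose a basis of their span with maximal determinant. By Cramer's rule, every functional in the list has coefficients in $[-1,1]$ in this basis. Round the coefficients to multiples of $\eta/C$ and discard repetitions. This changes the seminorm by a factor of at most $1+\eta/3$, and leaves at most $C\eta^{-C}$ functionals. ∎

**Proposition 8.1.** *With $C(\log(N+2))^C$ operations per update or query, one can maintain $E$ and $f$ so as to answer the following query. Given a cube $B$ containing at least two points of $E$, return at most $d+1$ linear functionals of $(P,t)$ whose largest absolute value is equivalent to $T(B;P,t)$. Between updates, the answer depends only on $B$.*

*Proof.* For each grid, maintain the forest of branching cubes, each joined to its nearest branching ancestor. At a vertex $v$, let $u_v$ list the unknowns of $v$ and of its children. This vector has bounded dimension.

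Attach a pendant edge to $v$. It carries the equations (7.1) for $v$ and the costs of the terminal children of the first kind. The edge from $v$ to a vertex $v'$ below it carries one of two things. If $v'$ is a child of $v$, it carries the equations identifying the two copies of the unknowns of $v'$. Otherwise it carries the cost of the terminal child $Q$ with $\hat Q=v'$.

Thus, up to a constant factor, each edge carries an extended polyhedral seminorm in $t$ and the vectors at its ends. An update changes $O(1)$ edges.

Maintain top trees for this forest. The *value* of a cluster is the minimum, over the vectors at its non-boundary vertices, of the $\ell^p$ sum of its edge seminorms. It is a function of $t$ and at most two boundary vectors. When two clusters are joined, their values combine by the operation in Lemma 8.1.

At a cluster of height $i$ we store the approximation given by that lemma with $\eta=i^{-2}$. The operation is monotone and homogeneous in $(\phi_1,\phi_2)$. So every stored value is correct within a factor
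$$\prod_{i\ge1}(1+i^{-2})\lesssim1.$$
Heights are $O(\log N)$. Hence each join, and therefore each update, costs $C(\log(N+2))^C$ operations.

To obtain $T_v$, cut the edge above $v$, expose $v$, read the value at the root cluster, and eliminate all coordinates of $u_v$ other than $P_v$. Then undo every change made to memory. Doing this for each $v_j$ gives a polyhedral seminorm equivalent to $T(B;\cdot,\cdot)$. Keep only a basis of maximal determinant from its list of functionals. This changes it by a factor of at most $d+1$. ∎

## 9. Proof of Theorem 1.1

We maintain the range trees and sorted lists of Section 3 and the structure of Proposition 8.1. This gives the bounds on updates and storage. It remains to define $F$ and $M$ and to evaluate them. Every choice below is made by a fixed rule, so all queries between two updates concern the same $F$.

### 9.1 The test norms

Set $A=8h/\epsilon_*$, and let $B=B(y,r)$. If $E\cap A^{-1}B$ is empty, put $\Psi_\infty(B;P,t)=0$. If it is a single point $x$, put
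$$\Psi_\infty(B;P,t)=r^{-s}|P(x)-tf(x)|.$$
In both cases (4.3) follows from Lemma 3.1(c).

Otherwise let $\bar r=\max\{|x-y|:x\in E\cap A^{-1}B\}$. Let $\tilde T$ be the seminorm returned by Proposition 8.1 for the cube $B(y,2\bar r/\epsilon_*)$. By Proposition 7.1,
$$\Phi_\infty(B(y,2\bar r);P,t)\lesssim\tilde T(P,t)\lesssim\Phi_\infty(B(y,A\bar r);P,t).$$
Define
$$\Psi_\infty(B;P,t)=\min_{P'}\bigl(\tilde T(P',t)+|P-P'|_{y,r}\bigr). \tag{9.1}$$

We check (4.3). For the upper bound, let $G=tf$ on $E\cap B$, and take $P'=J_yG$. This works because $B(y,A\bar r)\subset B$.

For the lower bound, let $P'$ attain the minimum in (9.1), and let $G$ nearly attain $\Phi_\infty(B(y,2\bar r);P',t)$. Take a cutoff $\chi$ at scale $\bar r$, equal to $1$ near $B(y,\bar r)$ and supported in $B(y,2\bar r)$. The function $P'+\chi(G-P')$ equals $tf$ on $E\cap A^{-1}B$. By Lemma 3.1(c) and (2.1), its seminorm and its jet at $y$ satisfy the required bounds.

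We now run the construction with $k=\infty$ and these test norms. Each $\Psi_\infty(B;\cdot,\cdot)$ has a description of bounded size and is computed with $C(\log(N+2))^C$ operations. Deciding whether a cube is OK, finding its label, and computing $P_B$ then amount to boundedly many linear programs of bounded size.

### 9.2 A computable witness rule

Fix one call of the construction, with label $\mathcal A$ and radius $\rho$.

**Lemma 9.1.** *There is a constant $K_0$ such that, if $B$ is OK, then every cube $B'\subset K_0^{-1}B$ is OK.*

*Proof.* Take $K_0\ge A/\theta$, so that $B'\subset B^\flat$. If $B^\flat$ contains at most one point of $E$, we are done. Otherwise $B$ carries a label $\mathcal B$ with $w(\mathcal B)>w(\mathcal A)$.

Apply Lemma 4.3 to $B$ at the center $c$ of $B'$. There is no loss of order, since $k=\infty$. For a constant $C_1$, the polynomials $U_\beta^c/C_1$ satisfy the hypothesis of Lemma 4.2 for $B'$. Let $\tau=r_{B'}/r_B\le1/K_0$. By (2.2), their minor at $B'$ with columns $\mathcal B$ is $C_1^{-\#\mathcal B}\tau^{-w(\mathcal B)}$. A minor with columns $\mathcal B'$ is at most $C\tau^{-w(\mathcal B')}$.

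The weight takes finitely many values. So for large $K_0$, the largest minor has a column set of weight at least $w(\mathcal B)$. By Lemma 4.2, $B'$ is OK. ∎

Call the radii $\rho2^{-i}$, $i\ge0$, *allowed*. If $B(y,\rho)$ is OK, put $\delta(y)=\rho$. Otherwise find an allowed $r$ such that $B(y,r)$ is OK and $B(y,2r)$ is rigid, and put
$$\delta(y)=2r,\qquad W(y)=B(y,2r).$$
By Lemma 9.1, this is a witness rule with $K=2K_0$.

**Lemma 9.2.** *Such an $r$ can be found by testing $O(\log(N+2))$ cubes, with $C(\log(N+2))^C$ operations in total.*

*Proof.* Call the numbers $A\theta^{-1}|x_i-y_i|$, for $x\in E$ and $1\le i\le n$, *critical*. They form $2n$ sorted lists with access by rank. As $r$ varies, the set $E\cap B(y,r)^\flat$ changes only at critical radii.

We keep allowed radii $r_1<r_2$ with $B(y,r_1)$ OK and $B(y,r_2)$ rigid. Initially $r_2=\rho$, and $r_1$ is below every positive critical radius. Suppose one of the lists has entries in $(2r_1,r_2/2)$. Round their median up to an allowed radius, test it, and replace $r_1$ or $r_2$ accordingly. This at least halves the number of such entries. After $O(\log(N+2))$ tests, the interval $(2r_1,r_2/2)$ contains no critical radius.

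On that interval, either $B(y,r)^\flat$ always contains at most one point of $E$, or $\Psi_\infty(\theta B(y,r);\cdot,\cdot)$ is given by (9.1) with one fixed $\tilde T$. In the first case every such cube is OK. In the second, being OK means that one of boundedly many linear systems of bounded size is feasible. The coefficients of these systems are polynomials in $r^{\pm1}$ and $r^{n/p}$.

By elimination, the answer is determined by the signs of boundedly many computable sums $\sum_ic_ir^{\nu_i}$. The exponents are distinct and come from a fixed finite set. Such a sum, if not identically zero, can vanish only when $r$ is within a constant factor of one of the numbers $|c_i/c_{i'}|^{1/(\nu_{i'}-\nu_i)}$, since otherwise one term dominates.

Test the allowed radii in $[r_1,r_2]$ that lie within a sufficiently large constant factor of these numbers, of $r_1$, or of $r_2$. There are boundedly many, and the answer is constant across each gap between them. The first is OK and the last is rigid, so we find a pair $r,2r$ as required. ∎

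### 9.3 The interpolant

Let $B_0=B(0,2/\epsilon)$, so that $\epsilon B_0=[-2,2]^n$. Put
$$M=\min_P\Psi_\infty(\theta B_0;P,1),$$
and let $P_0$ attain the minimum. By (4.3), $M\lesssim\|f\|_E$.

Let $F_0$ be given by Proposition 4.1 for $B_0$, the empty label, $P_0$ and $t=1$. Take a fixed piecewise polynomial $C^m$ cutoff $\chi$, equal to $1$ on $[-1,1]^n$ and supported in the interior of $[-2,2]^n$. Define
$$F=P_0+\chi(F_0-P_0).$$
Then $F=f$ on $E$. By Proposition 4.1, Lemma 3.1(c) and (4.3),
$$\|f\|_E\le\|F\|\lesssim\Phi_\infty(B_0^\flat;P_0,1)\lesssim M\lesssim\|f\|_E.$$
This proves assertions 1 and 2. Computing $M$ and $P_0$ requires one test norm.

To evaluate at $z$ the derivatives of the function produced by a call of the construction, we proceed as follows.

1. Compute $\delta(z)$. By Lemma 5.1, every CZ cube $Q$ with $z\in2Q$ has $\ell_Q\approx\delta(z)$. List the boundedly many candidates, and decide which are CZ cubes by computing $\delta(y_Q)$.
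2. For each small one, find $x_Q$ with the range tree and run the path procedure. This takes $O(\log(N+2))$ evaluations of $\delta$. Then compute $P_Q$.
3. Compute the derivatives of each $F_Q$ at $z$, either directly or by a recursive call.
4. Differentiate $\sum_Q\varphi_QF_Q$ at $z$.

Each call makes boundedly many recursive calls, and the depth is at most $\operatorname{ht}(\emptyset)+1$. By Lemma 9.2, a query therefore uses $O(\log^2(N+2))$ test norms and $C(\log(N+2))^C$ operations in all. This proves assertion 3 and completes the proof of Theorem 1.1. ∎

**Remark 9.1.** The theorem also holds for the inhomogeneous norms of $W^{m,p}(\mathbb R^n)$ and $C^m(\mathbb R^n)$, with $E\subset[-1,1]^n$. Let $P_0$ minimize $\Psi_\infty(\theta B_0;P,1)+|P|_{B_0}$, let $M$ be the minimum, and take $F=\chi F_0$. Then $\|F\|_{W^{m,p}}\lesssim M$ by Proposition 4.1. Taking $P=J_0G$ shows that $M\lesssim\|G\|_{W^{m,p}}$ for every interpolant $G$.
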